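# Sub-logarithmic overhead for quantum compilation, and quasi-linear circuits for quantum Turing machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Translating a quantum circuit of size $m$ into another gate set by the Solovay–Kitaev theorem multiplies its size by a power of $\log(m/\varepsilon)$. We show that the same power of $\log\log(m/\varepsilon)$ suffices, for every finite source gate set and every inverse-closed universal target gate set. For Clifford+$T$ the factor drops to $O(3^{\log^* m})$. For circuits of arbitrary two-qubit gates and inverse-polynomial error it is $2^{O(\sqrt{\log\log m})}$. All our circuits are unitary. We also simulate $t$ steps of any multitape quantum Turing machine by a circuit of size $t\,\mathrm{polylog}\,t$, improving Yao's quadratic bound.

## 1. Introduction

How much time is lost in passing from one model of quantum computation to another? Wang and Ying [WY] simulate $t$ steps of a quantum Turing machine (QTM) on a quantum random access machine in time $t^2\,\mathrm{polylog}(t/\varepsilon)$. The two factors come from two basic results: Yao's simulation of QTMs by circuits, and Solovay–Kitaev compilation. We improve both.

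### Conventions

Circuits are unitary, and their gates act on at most two qubits. A circuit $C$ **$\varepsilon$-implements** a unitary $U$ if, for some phase $\phi$ and all unit vectors $\psi$,
$$\|C(\psi\otimes|0\rangle)-e^{i\phi}\,U\psi\otimes|0\rangle\|\le\varepsilon .$$
Here $|0\rangle$ is a register of ancillas. Errors add under composition, even when ancillas are reused. Logarithms are to base 2, and $\log^*$ is the iterated logarithm.

A **universal gate set** is a finite set of gates, closed under inverses, that generates a dense subgroup of $PU(4)$ on two qubits. It has **exponent** $c\ge1$ if every two-qubit unitary is within $\delta$, up to phase, of a word of length $O(\log^c(1/\delta))$. Clifford+$T$ means $\{H,T,T^\dagger,\mathrm{CNOT}\}$. A **rotation** is a gate $Z_\theta=\mathrm{diag}(1,e^{i\theta})$.

### Previous results

By the Solovay–Kitaev theorem [Ki, DN], every universal gate set has an exponent. Kuperberg [Ku] showed that $c=1.441$ always works. Sets with algebraic entries have exponent 1 [HRC, BG]; see [RS] for Clifford+$T$ algorithms.

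Compiling $m$ gates one at a time therefore gives size $O(m\log^c(m/\varepsilon))$. To my knowledge, this was the best general bound for unitary circuits. It is of order $m\log m$ even for Clifford+$T$ and constant error. Randomized compilation [Ca, Ha] saves a constant factor. Rotations that act in parallel can be batched [Gi], but this does not apply to sequential gates.

Recently Zhang, Tan, Kothari, Gosset and Gidney [ZTKGG] compiled $m$ arbitrary two-qubit gates into $O(m)$ Clifford+$T$ gates with error $1/\mathrm{poly}(m)$. Their circuits are *adaptive*: intermediate measurements decide which gates are applied. Their gadgets also use exact Clifford and Toffoli gates. They ask whether adaptivity can be avoided.

For $t$ steps of a QTM, the known circuit sizes are $O(t^2)$ for one tape [Ya, MW] and $O(t^{k+1})$ for $k$ tapes [NO].

### New results

Throughout, $m\ge2$ and $0<\varepsilon\le1/2$. Constants may depend on the gate sets.

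**Theorem 1 (every universal gate set).** Let $\mathcal A$ be a finite gate set, and let $\mathcal G$ be universal with exponent $c$. Put $\ell=\log(m/\varepsilon)$. Every $\mathcal A$-circuit of size $m$ is $\varepsilon$-implemented by a $\mathcal G$-circuit with $\ell^{O(1)}$ ancillas and size
$$O\big(m\,(\log\log(m/\varepsilon))^{c}\big)+\ell^{O(1)} .$$

This reduces the Solovay–Kitaev overhead exponentially, with no arithmetic assumption on either gate set.

**Theorem 2 (Clifford+$T$).** Let $\mathcal A$ be a finite gate set. Every $\mathcal A$-circuit of size $m$ is implemented *exactly* by $O(m\,3^{\log^*m})$ Clifford+$T$ gates together with $O(\log^3m)$ rotations. Hence it is $\varepsilon$-implemented by a Clifford+$T$ circuit of size
$$O\big(m\,3^{\log^*m}+\log^3 m\cdot\log(1/\varepsilon)\big).$$

**Theorem 3 (arbitrary gates).** Fix a universal gate set $\mathcal G$ and $k\ge1$. Every circuit of $m$ arbitrary two-qubit gates is $m^{-k}$-implemented by a $\mathcal G$-circuit of size
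$$m\cdot2^{O(\sqrt{\log\log m})}=m(\log m)^{o(1)} .$$

So the logarithmic overhead can be removed without adaptivity. These bounds do not reach the constant overhead asked for in [ZTKGG], which remains open.

**Theorem 4 (Turing machines).** Fix a $k$-tape QTM with unitary evolution $U$. There is a finite gate set over which, for each $t\ge2$, a circuit of size $t(\log t)^{O(1)}$ implements $U^t$ exactly on the initial configurations with input length at most $t$. A classical RAM can print the circuit in time $t(\log t)^{O(1)}$.

Suppose the amplitudes are polynomial-time computable. Printing this circuit and applying Solovay–Kitaev then improves the simulation of [WY] from $t^2\,\mathrm{polylog}(t/\varepsilon)$ to $t\,\mathrm{polylog}(t/\varepsilon)$.

## 2. Tools

We use the following standard facts.

* Up to phase, a unitary on $O(1)$ qubits is exactly a product of $O(1)$ Hadamards, CNOTs and rotations. A state of dimension $K$ can be prepared with $K^{O(1)}$ arbitrary two-qubit gates.
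* A Boolean circuit of size $s$ can be evaluated reversibly, with its scratch space erased, by $O(s)$ Clifford+$T$ gates. In particular, the Hamming weight of $s$ bits and the reflection about $|0^s\rangle$ each cost $O(s)$ gates.
* Up to phase, each rotation is within $\delta$ of a one-qubit Clifford+$T$ word of length $O(\log(1/\delta))$ [HRC, BG].

We also use linear combinations of unitaries [CW] and oblivious amplitude amplification [BCCKS].

**Lemma 5.** Let $V$ be a unitary on data and ancillas, and let $A=\langle0|V|0\rangle$ be the resulting operator on the data. Suppose $\|2A-U\|\le\eta\le1$, where $U$ is unitary. Let $R=I-2|0\rangle\langle0|$ act on the ancillas. Then $S=-VRV^\dagger RV$ implements $U$ with error at most $\sqrt{10\eta}$.

*Proof.* Expanding both reflections gives $\langle0|S|0\rangle=3A-4AA^\dagger A$. Substituting $A=(U+E)/2$ with $\|E\|\le\eta$ shows that this is within $5\eta$ of $U$. Hence
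$$\|S(\psi\otimes|0\rangle)-U\psi\otimes|0\rangle\|^2=2-2\,\mathrm{Re}\,\big\langle U\psi,\langle0|S|0\rangle\psi\big\rangle\le10\eta.\qquad\square$$

## 3. Every universal gate set

We compile a block of $N$ gates crudely, with error $1/\mathrm{poly}(N)$ per gate. The errors are known, so we cancel them by a linear combination of runs in which Pauli operators are inserted.

The difficulty is that the circuitry inserting the Paulis must also be crude, since even CNOT may not be available exactly. We design this circuitry so that its own errors amount to insertions that it can produce.

An **ideal gate** is an arbitrary two-qubit gate. We will use so few that they can all be approximated very accurately at the end.

**Proposition 6.** Fix a $q$-qubit unitary $g$. Let $K\ge1$, let $n\ge\max(2,K^2)$ be a power of two, and put $N=n^3$. Let $C=g_N\cdots g_1$, where each $g_s$ is $g$ applied to some $q$ data qubits. Then $C$ can be implemented with error $O(N^{-K/2})$ using

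* $O(N\log^cN)$ gates from $\mathcal G$, and
* $O(n^2(K\log n)^d)$ ideal gates and ancillas, where $d$ is a constant.

We prove this in Sections 3.1–3.4.

### 3.1 Inserting sparse patterns of Paulis

We need a standard fact from multiple-choice hashing.

**Lemma 7.** There are functions $f_1,\dots,f_8:[n^2]\to[n]$ with the following property. For every $I\subseteq[n^2]$ with $|I|\le K$, one can choose $e(i)\in[8]$ for each $i\in I$ so that the values $f_{e(i)}(i)$ are distinct.

*Proof.* Choose all values independently and uniformly. By Hall's theorem, failure requires a set of $u$ indices, with $2\le u\le K$, whose $8u$ values lie in a set of size $u-1$. This has probability at most
$$\sum_{u=2}^K n^{2u}\,n^u\,(K/n)^{8u}\le\sum_{u\ge2}n^{-u}\le\tfrac12 .\qquad\square$$

Identify the **sites** $s\in[N]$ with pairs $(i,j)\in[n^2]\times[n]$ in lexicographic order. Call $i$ the **row** and $j$ the **column**.

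For $v=(v',v'')\in\mathbb F_2^{2q}$, let $P_v=X^{v'}Z^{v''}$, so that $P_uP_v=\pm P_{u+v}$. All Paulis below are taken in this real form. A **pattern** $p$ assigns a vector $p_s\in\mathbb F_2^{2q}$ to each site. Put
$$C(p)=(g_NP_{p_N})\cdots(g_1P_{p_1}),$$
where $P_{p_s}$ acts on the qubits of $g_s$. Thus $C(0)=C$.

We introduce $O(n^2)$ ancilla qubits, called **ports**:

* a selector bit $y_{i,e}$ for each $i\in[n^2]$ and $e\in[8]$;
* a word $w_{e,b,j}\in\mathbb F_2^{2q}$ for each $e\in[8]$ and $b,j\in[n]$.

When the ports are in a basis state $a=(y,w)$, site $s=(i,j)$ **reads**
$$\pi_s(a)=\sum_{e=1}^8y_{i,e}\,w_{e,f_e(i),j}.$$

Let $p$ have at most $K$ nonzero rows. Choose $e(i)$ for these rows as in Lemma 7, using a fixed matching algorithm. Define the port state $a(p)$ by setting
$$y_{i,e(i)}=1,\qquad w_{e(i),f_{e(i)}(i),j}=p_{(i,j)}$$
for each nonzero row $i$ and each $j$, with all other ports zero. The assignments do not conflict, and $\pi_s(a(p))=p_s$ at every site.

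Let $\Lambda_s=\sum_a|a\rangle\langle a|\otimes P_{\pi_s(a)}$. It involves only eight selectors, eight words and $q$ data qubits. So all the $\Lambda_s$ are copies of one unitary $\Lambda$ on $O(1)$ qubits.

### 3.2 The crude circuit and its faults

Approximate $g\Lambda$ by a $\mathcal G$-circuit $\Gamma$, to within a sufficiently small constant times $N^{-2}$. This takes $O(\log^cN)$ gates. Expanding $g^\dagger\Gamma\Lambda^\dagger$ in Paulis gives, up to a global phase,
$$\Gamma=g\Big(I+\sum_Q\alpha_QQ\Big)\Lambda,\qquad \alpha:=\sum_Q|\alpha_Q|\le\frac1{2N^2}.$$
Here $Q$ ranges over all Paulis, including the identity, on the data *and port* qubits of $\Lambda$.

Let $W=\Gamma_N\cdots\Gamma_1$, with one copy of $\Gamma$ at each site. If $\alpha=0$, then $W$ already implements $C$. So assume $\alpha>0$.

A **fault** is a pair $(s,Q)$. A **fault set** $F$ contains at most one fault per site. Multiplying out gives
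$$W=\sum_F\alpha_FW_F,\qquad \alpha_F=\prod_{(s,Q)\in F}\alpha_Q .$$
In $W_F$, site $s$ applies $g_sQ\Lambda_s$ if $(s,Q)\in F$, and $g_s\Lambda_s$ if it has no fault.

Paulis send port basis states to port basis states, up to sign. Hence, for $p$ with at most $K$ nonzero rows,
$$W_F\big(|a(p)\rangle\otimes\psi\big)=\pm|a'\rangle\otimes C(p*F)\psi .$$
The sign, the state $a'$ and the pattern $p*F$ come from a classical simulation. Each site reads the current ports. A fault at that site then adds its data part to the value read, flips some port bits, and contributes a sign.

Let $\chi(p,F)$ be the total sign if $a'=a(p)$, and $0$ otherwise. Then
$$A(p):=\langle a(p)|W|a(p)\rangle=C(p)+\sum_{F\ne\emptyset}\alpha_F\,\chi(p,F)\,C(p*F).\tag{1}$$

The key point is that faults do not spread far, although the ports are shared.

**Lemma 8.** If the support of $p$ and the sites of $F$ lie in a rectangle $I\times J$, then so does the support of $p*F$.

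*Proof.* In $a(p)$, every nonzero selector has its row in $I$, and every nonzero word has its column in $J$. A fault at $(i,j)$ changes only selectors of row $i$ and words of column $j$. So both properties hold throughout $W_F$.

A site outside $I\times J$ has no fault, and either all its selectors or all its words are zero. It therefore contributes the zero vector. $\square$

### 3.3 Inverting the errors

A **history** is a sequence $h=(F_1,\dots,F_r)$ of nonempty fault sets, with $r\ge0$. Its size is $|h|=\sum_i|F_i|$. Call $h$ **short** if $|h|\le K$. Call it an **overflow** if it is not short but becomes short when its last set is deleted.

For the empty history put $p_\emptyset=0$ and $\beta_\emptyset=1$. For short $h$ and nonempty $F$, define
$$p_{hF}=p_h*F,\qquad \beta_{hF}=-\beta_h\,\alpha_F\,\chi(p_h,F).$$
By Lemma 8 and induction, $p_h$ is supported in the rectangle spanned by the rows and columns of the faults of $h$. If $h$ is short, $p_h$ thus has at most $K$ nonzero rows, so the definition makes sense.

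For short $h$, equation (1) says
$$\beta_hC(p_h)=\beta_hA(p_h)+\sum_{F\neq\emptyset}\beta_{hF}C(p_{hF}).$$
Starting from the empty history and substituting repeatedly gives the finite identity
$$C=\sum_{h\text{ short}}\beta_hA(p_h)+\sum_{h\text{ overflow}}\beta_hC(p_h).\tag{2}$$

Encode a history of size $u$ as a list of $u$ triples $(s,Q,b)$. List the faults of $F_1$ in order of site, then those of $F_2$, and so on. The bit $b$ marks the first fault of each set. This encoding is injective.

Put $\mu=2N\alpha\le1/N$. Each $|\beta_h|$ is either $0$ or the product of $|\alpha_Q|$ over the faults of $h$. So the histories of size $u$ in (2) have total weight at most $\mu^u$. Therefore
$$\Big\|C-\sum_{h\text{ short}}\beta_hA(p_h)\Big\|\le\sum_{u>K}\mu^u\le N^{-K}.\tag{3}$$

### 3.4 Implementing the sum with one use of $W$

Define a random **seed** $\rho$ with the following independent parts.

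* A length, equal to $u\in\{0,\dots,K\}$ with probability $\mu^u/2$, and to $\bot$ with the remaining probability.
* $K$ triples $(s,Q,b)$, in which $s$ and $b$ are uniform and $Q$ has probability $|\alpha_Q|/\alpha$.

The seed is **good** if its length is some $u\neq\bot$ and its first $u$ triples encode a history $h$ with $\beta_h\ne0$. Each such $h$ occurs with probability
$$\frac{\mu^{|h|}}2\prod_{\text{faults of }h}\frac{|\alpha_Q|}{2N\alpha}=\frac{|\beta_h|}2 .$$

Let $V$ be the following circuit. All steps except step 3 use ideal gates.

1. Prepare $\sum_\rho\sqrt{\Pr[\rho]}\,|\rho\rangle$.
2. If $\rho$ is not good, flip a reject qubit. If it is good, XOR $a(p_h)$ into the ports and multiply by the phase $\beta_h/|\beta_h|$. Erase all scratch space.
3. Apply $W$, unconditionally.
4. If $\rho$ is good, XOR $a(p_h)$ into the ports again.
5. Undo step 1.

Projecting the seed, the ports and the reject qubit onto zero gives
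$$\langle0|V|0\rangle=\frac12\sum_{h\text{ short}}\beta_hA(p_h).$$
By (3) and Lemma 5, we obtain an implementation of $C$ with error $O(N^{-K/2})$. It uses $W$ twice and $W^\dagger$ once. Since $\mathcal G$ is closed under inverses, these cost $O(N\log^cN)$ gates from $\mathcal G$.

It remains to count the ideal gates. Steps 1 and 5 cost $\mathrm{poly}(K,\log n)$. For steps 2 and 4, first look up $f_1(i),\dots,f_8(i)$ for the at most $K$ rows in the seed. Scanning the table costs $O(Kn^2\log n)$ gates.

By Lemma 8 and its proof, the classical simulations along $h$ involve at most $K^2$ sites and only the ports attached to those sites. So $p_h$, all the values $\chi$, and the list of nonzero entries of $a(p_h)$ can be computed in time $\mathrm{poly}(K,\log n)$. The phase is a computed sign times at most $K$ factors $\alpha_Q/|\alpha_Q|$, each applied by a diagonal gate of constant size.

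Writing the list into the ports costs $\mathrm{poly}(K,\log n)$ gates per port. The reflections cost a constant number of gates per ancilla. The total is $n^2\,\mathrm{poly}(K,\log n)$, which proves Proposition 6. $\square$

### 3.5 Proof of Theorem 1

We may assume that $\ell$ is large.

First reduce to a single gate. Let $g=\bigotimes_{A\in\mathcal A}A$, and give each $A\in\mathcal A$ its own dummy qubits. To apply $A$ to the data, apply $g$ with the factor $A$ on the data and every other factor on its dummy qubits. At the end, the dummy qubits are in a known product state, which $O(1)$ ideal gates reset.

Let $n$ be a power of two with $n=\Theta(\ell^{\,d+c+2})$. Choose $K=O(\ell/\log N)$ so that the error in Proposition 6 is at most $\varepsilon/(4m)$. Then $K\le\ell$ and $n\ge K^2$.

Cut the circuit into blocks of $N$ gates and apply Proposition 6 to each, reusing the ancillas. A block has $\ell^{O(1)}$ ideal gates. Approximate each by $O(\ell^c)$ gates from $\mathcal G$, with total error at most $\varepsilon/(4m)$ per block. This costs
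$$O\big(n^2(\ell\log n)^d\,\ell^c\big)=O(n^3)=O(N)$$
gates per block. The full blocks therefore cost $O(m\log^cN)=O(m\log^c\ell)$ gates, with total error at most $\varepsilon/2$.

Fewer than $N$ copies of $g$ are left over. Compile these and the reset gates one at a time, with total error $\varepsilon/2$. This costs $O(N\ell^c)=\ell^{O(1)}$ gates. $\square$

The table in Lemma 7 can be found efficiently at inverse-polynomial error. A random table works with probability at least $1/2$, and it can be checked exhaustively in time $n^{O(K)}=(m/\varepsilon)^{O(1)}$.

## 4. Clifford+$T$ and arbitrary gates

With exact Toffoli gates, errors can be cancelled exactly. This allows the construction to be iterated.

**Lemma 9 (thinning).** There is a constant $\kappa$ with the following property. Consider a circuit of Clifford+$T$ gates and rotations. Suppose at most $r$ rotations are *marked*, and they use at most $a$ distinct angles, where $a\ge1$. Let $N$ be an integer with $2\le N\le r$.

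For each marked angle $\theta$, let $B_\theta$ be a possibly empty one-qubit Clifford+$T$ word within $1/(8N)$ of $Z_\theta$, up to phase. Let $L$ be the total length of these words over all marked gates.

Then the circuit is implemented exactly by one consisting of:

1. two copies of each unmarked gate and one copy of its inverse;
2. $O(L+r)$ further Clifford+$T$ gates;
3. at most $\kappa a(r/N)\log N$ new rotations, with at most $\kappa a\log N$ distinct angles.

*Proof.* Pad with at most $N$ marked copies of $Z_0=I$, represented by the empty word. Then cut the circuit into at most $2r/N$ blocks, each with exactly $N$ marked gates.

*A gadget for one rotation.* Up to phase, $Z_\theta=B_\theta E$ with $\|E-I\|\le1/(8N)$. Write $E=\sum_{v=0}^3c_vP_v$ in the Pauli basis, and put $\lambda=2^{1/N}$. Then
$$\sum_v|c_v|\le1+\frac1{2N}\le\lambda .$$
Let $\sigma=\sum_v|c_v|/\lambda$, and define three-qubit unit vectors
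$$|\xi_\theta\rangle=\sum_{v=0}^3 e^{i\arg c_v}\sqrt{|c_v|/\lambda}\,|v\rangle+\sqrt{1-\sigma}\,|4\rangle,$$
$$|\zeta_\theta\rangle=\sum_{v=0}^3\sqrt{|c_v|/\lambda}\,|v\rangle+\sqrt{1-\sigma}\,|5\rangle .$$

Let SEL apply to the data the Pauli named by the two low bits of the ancilla. This takes one controlled-$Z$ and one CNOT. We have $\langle\zeta_\theta|\mathrm{SEL}|\xi_\theta\rangle=E/\lambda$.

*One block.* Give each marked gate in the block its own three ancillas. Let $V$ do the following.

* Prepare all the states $\xi_\theta$.
* Run the block, with each marked gate replaced by SEL followed by $B_\theta$.
* Apply the inverses of circuits preparing the states $\zeta_\theta$.

Up to phase, $\langle0|V|0\rangle$ is $\lambda^{-N}=1/2$ times the unitary of the block. Lemma 5 with $\eta=0$ implements the block exactly.

*Batching the preparations.* Each preparation consists of $O(1)$ Clifford gates and rotations that depend only on $\theta$. Preparations with the same $\theta$ act on disjoint qubits, so we run them in lockstep. Their rotations then occur in layers $Z_\phi^{\otimes u}$ with $u\le N$.

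Implement each such layer by Hamming-weight phasing [Gi]. Compute the Hamming weight of the $u$ qubits, apply $Z_{2^i\phi}$ to its $i$-th bit, and uncompute. This is exact, and uses $O(u)$ Clifford+$T$ gates and $O(\log N)$ rotations.

Each block thus has $O(a\log N)$ new rotations. Their angles $\pm2^i\phi$ come from a single set of size $O(a\log N)$, common to all blocks. The SEL gates, Hamming weights and reflections cost $O(N)$ gates per block. Summing over the blocks proves the lemma. $\square$

When iterating the lemma, we regard the ancillas of one round as data in the next.

### Proof of Theorem 2

Decompose each gate of $\mathcal A$ into Clifford gates and rotations. Only finitely many angles occur. Choose an integer constant $x_0$ such that $(\log x_0)^2$ is at least their number, and
$$2\kappa(\log x)^2\le x\quad\text{for all }x\ge x_0 .$$
Choose $M=O(m)$, with $M\ge m$, so that there are at most $M/x_0$ rotations. We may assume that $m$ is large.

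We maintain the following invariant, starting at $x=x_0$:

> The circuit has at most $M/x$ rotations, with at most $(\log x)^2$ distinct angles.

While $x\le\frac14\log m$, mark all rotations and apply Lemma 9 with $r=M/x$ and $N=4^x$. This is allowed because $N\le\sqrt m\le r$. Each $B_\theta$ can be chosen of length $O(x)$, so $L=O(M)$.

The number of new angles is at most $2\kappa x(\log x)^2\le x^2$. The number of new rotations is at most $x^2r/N\le M/2^x$. So the invariant now holds with $2^x$ in place of $x$.

After at most $\log^*m$ rounds we have $\frac14\log m<x\le m^{1/4}$. Apply the lemma once more, with $N=r=\lceil M/x\rceil$. Again $L=O(r\log m)=O(M)$. The number of rotations that remain is at most
$$\kappa(\log x)^2\log N=O(\log^3m).$$

Each round changes the Clifford+$T$ count from $s$ to at most $3s+O(m)$. The final count is therefore $O(m\,3^{\log^*m})$. Approximating each remaining rotation to error $\varepsilon/O(\log^3m)$ gives the second assertion. $\square$

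### Proof of Theorem 3

Now all the angles may be different. As in [ZTKGG], we split angles into digits. We use digits of geometrically growing lengths and remove one length per round. Assume $m$ is large, and put $\varepsilon=m^{-k}$.

Decompose the circuit into $O(m)$ Clifford gates and rotations. Truncate each $\theta/2\pi\in[0,1)$ to $D=\lceil(k+2)\log m\rceil$ binary places. The total error is at most $\varepsilon/3$. Put
$$\Delta=2^{\lceil\sqrt{\log\log m}\,\rceil},\qquad b_j=\Delta^j,\qquad N_j=2^{4b_j}.$$
Let $J$ be the largest index with $N_J\le m$. Then $1\le J\le\sqrt{\log\log m}$ and $D=O(b_{J+1})$.

Factor each rotation as follows.

* Each of the first $5b_1$ binary places gives one **carried** rotation.
* For $1\le j\le J$, cut the places $5b_j+1,\dots,5b_{j+1}$ into $O(\Delta)$ groups of at most $b_j$ consecutive places. For $j=J$, end at place $D$ instead. Each group gives one **level-$j$** rotation.

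Choose a constant $C_0\ge1$ so that the carried rotations, and the rotations of each level, number at most $C_0\Delta m$. The level-$j$ rotations and their inverses use $O(\Delta2^{b_j})$ angles. Each is within $2\pi\,2^{-5b_j}\le1/(8N_j)$ of the identity.

Put $r_j=3^jC_0\Delta m$. Before round $j$ we maintain two properties:

* There are at most $r_j\Delta/(2b_j)$ carried rotations, with at most $2^{b_j}$ angles.
* All other rotations have level at least $j$, and each such level has at most $r_j/3$ of them.

Both hold for $j=1$.

In round $j$, mark the carried and the level-$j$ rotations. There are at most $r_j$ of them, with at most $a=2^{2b_j}$ angles. Apply Lemma 9 with $N=N_j\le r_j$. Use the empty word for level-$j$ angles, and words of length $O(b_j)$ for the others. Then $L=O(\Delta r_j)$.

Declare the new rotations to be carried. Their number is at most
$$4\kappa b_j\,2^{-2b_j}r_j\le\frac{r_j}{b_j}\le\frac{r_{j+1}\Delta}{2b_{j+1}},$$
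and they have at most $4\kappa b_j2^{2b_j}\le2^{b_{j+1}}$ angles. The rotations of higher level are tripled. So both properties are preserved.

After round $J$, only carried rotations remain. Approximate each with $O(\log m)=O(b_{J+1})$ gates, with total error $\varepsilon/3$. This costs $O(\Delta r_{J+1})$ gates.

Round $j$ adds $O(\Delta r_j)$ Clifford+$T$ gates, and later rounds multiply these by $3^{J-j}$. The total size is
$$O(J\,3^J\Delta^2m)=m\,2^{O(\sqrt{\log\log m})}.$$
Finally, translate from Clifford+$T$ to $\mathcal G$ by Theorem 1, with error $\varepsilon/3$. The extra factor $O((\log\log m)^c)$ is absorbed in the bound. $\square$

## 5. Quasi-linear circuits for quantum Turing machines

A configuration of a $k$-tape QTM consists of a control state, the tape contents, and the vector $z\in\mathbb Z^k$ of head positions. One step changes the state and the scanned symbols, and moves each head by $-1$, $0$ or $1$. The amplitudes depend only on the state and the scanned symbols.

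The classical simulation of Pippenger and Fischer [PF] periodically recentres the tapes around the heads. Done directly in a quantum circuit, this leaves a record of earlier head positions and destroys interference. We reorder the computation so that the recentring shifts are conserved quantities, which can then be erased. Assume $t$ is large.

### Step 1: local events

This step adapts the localization idea of [ANW, MW]. Add one qubit, initially $|0\rangle$. For $x\in\mathbb Z^k$, let $\mathcal H_x$ be the span of the configurations with $z=x$. Define the **box** of $x$ to be $x+\{-1,0,1\}^k$.

Let $G_x$ exchange $|0\rangle\psi$ and $|1\rangle U\psi$ for all $\psi\in\mathcal H_x$, and fix the orthogonal complement of these vectors. Since $U$ is unitary, the subspaces moved by different $G_x$ are orthogonal. Hence $\prod_xG_x$ maps $|0\rangle\psi$ to $|1\rangle U\psi$ for every $\psi$.

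The operator $G_x$ is the identity unless $z$ lies in the box of $x$. On that box it is a fixed finite unitary. It acts on the extra qubit, the offset $z-x$, the control state, and cell $x_i$ of each tape $i$.

One step of the machine is thus a product of $3^k+1$ **layers**. The first $3^k$ layers apply the $G_x$, one residue class of $x$ modulo 3 at a time. The last layer flips the extra qubit back, using one operator for each box with centre in $3\mathbb Z^k$.

An **event** $(\tau,x)$ is the operator with centre $x$ in layer $\tau$, where $0\le\tau<(3^k+1)t$. Events in the same layer have disjoint boxes. Events with disjoint boxes commute.

Start every head at position $t+1$. Events with centres outside $[0,2t+2]^k$ act trivially during the computation, so we discard them.

### Step 2: a schedule with gaps at every scale

Let $\lambda=2^h$ be the least power of two that is at least $4\log t$. Let $v_0<v_1<\cdots$ be the nonnegative integers whose binary expansions have no $h$ consecutive ones. Put $\varphi(u)=3v_u$. This function has three properties.

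**(a)** For $u=O(t)$, we have $\varphi(u)\le12(u+1)$. Indeed, for $L\le2\log t$, a union bound shows that at most a fraction $L/\lambda\le1/2$ of the integers below $2^L$ are excluded.

**(b)** For every $j\ge0$, the image of $\varphi$ avoids the residues $-3\cdot2^j,\dots,-1$ modulo $3\lambda2^j$. Such a residue would force bits $j,\dots,j+h-1$ of $v_u$ to be ones.

**(c)** The number of $v_u$ below a given integer can be computed in time polynomial in $h$ and the integer's length, by dynamic programming over its digits. So preimages of points and intervals under $\varphi$ are efficiently computable.

For an event $(\tau,x)$, define
$$\sigma_0=\tau,\qquad\sigma_i=\varphi(\sigma_{i-1})+x_i\quad(1\le i\le k).\tag{4}$$
Its **time** is $\sigma_k$. By (a), all times lie in an interval $[0,2^L)$ with $t<2^L=O(t)$.

Suppose $(\tau,x)$ and $(\tau',x')$ have intersecting boxes and $\tau<\tau'$. Then $|x_i-x_i'|\le2$, while consecutive values of $\varphi$ differ by at least 3. By induction, $\sigma_i<\sigma_i'$ for all $i$.

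It follows that applying the events in order of time does not change their product. It also follows that events with equal times have disjoint boxes.

### Step 3: conserved anchors

**Lemma 10.** For each nonempty interval $I$ of times, there is a function $a_I(z)\in\mathbb Z^k$, computable in time $\mathrm{polylog}\,t$, such that:

1. $\|z-a_I(z)\|_\infty\le(7\lambda)^k|I|$;
2. $a_I$ is constant on the box of every event whose time lies in $I$.

*Proof.* Put $I_k=I$. For $i=k,\dots,1$, proceed as follows.

Let $j$ be least with $2^j\ge|I_i|$, and put $w=3\lambda2^j$. Call an integer a **wall** if it is congruent to $\max I_i+2$ modulo $w$. Let $a_i$ be the largest wall that is at most $z_i$. Define
$$I_{i-1}=\varphi^{-1}\big(\{\sigma-y:\sigma\in I_i,\ a_i\le y\le a_i+w\}\big),$$
replacing this interval by $\{0\}$ if it is empty. Finally set $a_I(z)=(a_1,\dots,a_k)$.

We have $w\le6\lambda|I_i|$ and $|I_{i-1}|\le|I_i|+w\le7\lambda|I_i|$. This proves the first claim. Property (c) gives the running time.

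For the second claim, fix an event $(\tau,x)$ with time in $I$, and let $z$ range over its box. We show by downward induction that $I_i$ does not depend on $z$ and contains $\sigma_i$. This holds for $i=k$.

Suppose it holds for $i$. If a wall were within distance 1 of $x_i$, then $\sigma_i-x_i$ would be congruent modulo $w$ to an integer in
$$[-|I_i|-2,\,-1]\subseteq[-3\cdot2^j,\,-1].$$
But $\sigma_i-x_i=\varphi(\sigma_{i-1})$, contradicting (b). So $a_i$ is the same for all $z$ in the box, and $a_i<x_i<a_i+w$. Hence $I_{i-1}$ does not depend on $z$ and contains $\sigma_{i-1}$. $\square$

### Step 4: the circuit

Store $z$ in binary, and store each tape in an array of slots. Put $W_j=(7\lambda)^k2^j$.

For each dyadic interval $I$ of length $2^j$, we build a circuit $\mathrm{Run}(I)$ that applies the events with times in $I$. It touches only slots $u$ with $|u|\le4W_j$. Both before and after it, slot $u$ of array $i$ holds cell $a_I(z)_i+u$ of tape $i$, for all such $u$.

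*Base case $j=0$.* At most one event at this time has $z$ in its box. Find it by trying the $3^k$ possible centres and inverting (4). If it exists, swap its $k$ cells into fixed registers, replace $z$ by $z-x$, and apply the fixed unitary of the event.

Then add $x$ back to the position register and swap the cells back. The new $z$ lies in the same box, so recomputing the event erases its description. The cost is $\mathrm{polylog}\,t$.

*Case $j>0$.* For each half $I'$ of $I$, in order, do the following.

1. Compute $d=a_{I'}(z)-a_I(z)$. Cyclically shift slots $-4W_j,\dots,4W_j$ of array $i$ so that slot $d_i$ moves to slot 0. Uncompute $d$.
2. Apply $\mathrm{Run}(I')$.
3. Compute $d$ from the current $z$, shift back, and uncompute $d$.

Since $\|d\|_\infty\le\frac32W_j$ and $4W_{j-1}=2W_j$, the first shift supplies all the slots that $\mathrm{Run}(I')$ needs, without wrapping around. By Lemma 10, the events in $I'$ preserve both anchors. So the second shift restores the layout in every branch of the superposition, and no record remains.

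A controlled cyclic shift costs $O(W_j\log t)$ gates, using one fixed shift per bit of $d_i$. The size $S_j$ of $\mathrm{Run}(I)$ therefore satisfies
$$S_j\le2S_{j-1}+2^j\,\mathrm{polylog}\,t .$$
Hence $S_L=t\,\mathrm{polylog}\,t$.

For $I=[0,2^L)$, the anchor is determined by the known initial head positions and never changes. Its window contains all of cells $0,\dots,2t+2$. So the input and output layouts are the same and are known in advance.

The circuit uses reversible classical gates and finitely many fixed unitaries, which decompose into a finite set of two-qubit gates. The recursion prints it with polylogarithmic work per gate. This proves Theorem 4. $\square$
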